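# Spectral expanders contain all bounded-degree spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every Δ there is a constant C such that every (n,d,λ)-graph with λ ≤ d/C contains every n-vertex tree of maximum degree at most Δ. This answers a 2007 question of Alon, Krivelevich and Sudakov.

## 1. Introduction

An *(n,d,λ)-graph* is a d-regular graph on n vertices, with d ≥ 1, whose non-trivial eigenvalues have modulus at most λ. Call an n-vertex graph *Δ-universal* if it contains every n-vertex tree of maximum degree at most Δ.

Alon, Krivelevich and Sudakov [1] showed that a large constant ratio d/λ forces all almost-spanning bounded-degree trees. They asked whether it forces Δ-universality. The best previous results known to us are the following.

- Han and Yang [11] proved universality for $d/\lambda\ge\Delta^{O(\sqrt{\log n})}$.
- Hyde, Morrison, Müyesser and Pavez-Signé [12] improved this to $d/\lambda\ge C(\Delta)\log^3n$. They remarked that going below $\log^{1+o(1)}n$ might need entirely new ideas.
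- A constant ratio suffices for trees with linearly many leaves, by Pavez-Signé [18]. It also suffices for paths, by the Hamiltonicity theorem of Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [7].

The question is recorded as open in [19]. We answer it.

**Theorem 1.** *For every Δ there is C such that every (n,d,λ)-graph with λ ≤ d/C is Δ-universal.*

Let $J$ be the all-ones matrix and $\|\cdot\|$ the operator norm. Call an $n\times n$ matrix $P$ *η-flat* if it is symmetric and non-negative, has zero diagonal and row sums in $[1-\eta,1+\eta]$, and satisfies $\|P-J/n\|\le\eta$. Theorem 1 follows by applying the next result to the normalised adjacency matrix.

**Theorem 2.** *For every Δ there is η > 0 such that, for every η-flat P, the graph $\{xy:P_{xy}>0\}$ is Δ-universal.*

Montgomery [16] proved that $G(n,C(\Delta)\log n/n)$ is Δ-universal with high probability; see [5] for recent work on this problem. Theorem 2 gives the sharp constant.

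**Corollary 3.** *Fix Δ. With high probability, the following are Δ-universal:*

*(a) the random d-regular graph, for fixed $d\ge d_0(\Delta)$;*

*(b) $G(n,(1+\delta)\log n/n)$, for fixed δ > 0.*

### Method

Our first step resembles the key observation of Montgomery, Pavez-Signé and Yan [17]. A random part of an expander, sampled at a suitable scale and then cleaned, can be a much better host than the expander itself, so the embedding should be finished there. They sample vertices, in order to finish with few spare vertices. We have no spare vertices and possibly constant degree, so we sample edges (Section 2).

We then finish analytically. We expand the number of embeddings around its value for the complete graph, in the spirit of [8]. The loop series of Chertkov and Chernyak [4] reduces the problem to a sum over subgraphs without leaves. Those with many branch vertices are controlled by the sampling, and those with few by the spectral gap. Our use of the local lemma to obtain large girth follows [13, 2].

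### Conventions and tools

The vertex set is $V=[n]$. The letter $C$ denotes a large constant that depends only on Δ and may change from line to line. In Section 2 it is absolute. Since $P-J/n$ has trace $-1$, flatness forces $n\ge1/\eta$. So we may assume $n$ is large in terms of all constants chosen before η.

Besides standard concentration inequalities, we use three results.

**Rounding** (Kyng, Luh and Song [14]). Let $X_i$ be independent finitely supported real random variables and $u_i$ real vectors. Some outcome satisfies
$$\Big\|\sum_i(X_i-\mathbb EX_i)u_iu_i^T\Big\|\le4\Big\|\sum_i\operatorname{Var}(X_i)(u_iu_i^T)^2\Big\|^{1/2}.$$

**Local lemma** (see [10, Theorem 1.1]). Consider events determined by independent variables, and write $B\sim B'$ if they share a variable. Suppose the bad events have weights $y_B\in[0,1)$ with $\Pr(B)\le y_B\prod_{B'\sim B}(1-y_{B'})$. Then with positive probability no bad event occurs. Conditional on this, any event $B_0$ has probability at most $\Pr(B_0)\prod_{B\sim B_0}(1-y_B)^{-1}$.

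**Converse mixing lemma** (Bilu and Linial [3]). Suppose a D-regular graph satisfies $\big|e(S,S')-D|S||S'|/n\big|\le\beta D\sqrt{|S||S'|}$ for all $S,S'$, where $\beta\le1$. Then its non-trivial eigenvalues have modulus $O(\beta(1+\log(1/\beta))D)$.

## 2. Sampling a better host

Consider subgraphs $H\subseteq K_n$ with minimum degree at least 2 and no component that is a cycle. A *branch vertex* is one of degree at least 3. The edges split into *chains*: paths, possibly closed, whose ends are branch vertices and whose interior vertices have degree 2. Let $\mathcal H(v,m)$ be the set of such $H$ with $v\ge1$ edges and $m$ chains. Each has at most $2m/3$ branch vertices.

For a D-regular graph $G$ on $V$, put
$$M=\frac{A_G}{D}-\frac{J-I}{n-1},\qquad |M|^H=\prod_{xy\in H}|M_{xy}|.$$
The matrix $M$ has zero diagonal and zero row sums. Its absolute row sums are at most 2.

**Proposition 4.** *There is an absolute constant C with the following property. For every ε > 0 there are $D\ge\varepsilon^{-2}$ and η > 0 such that the support of every η-flat matrix contains a D-regular spanning graph G satisfying:*

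- **(G1)** $\|M\|\le\varepsilon$.
- **(G2)** *The sum of $|M|^O$ over the k-cycles $O$ of $K_n$ is at most $C^k$. The sum over those through any given vertex is at most $C^kn^{-1/9}$.*
- **(G3)** *For all $v<n$ and all $m$, $\ \sum_{H\in\mathcal H(v,m)}|M|^H\le C^v(v/n)^{m/160}$.*

*Proof.* Take α small in terms of ε, and then an integer $b$ large in terms of α. Put
$$\gamma=b^{-100},\qquad g=\lfloor\log n/(4\log b)\rfloor,$$
and take η small in terms of γ.

**Step 1: bounded support.** Round each $P_{xy}$, $x<y$, randomly and without bias to an adjacent multiple of $\gamma^3$. The variance is at most $\gamma^3P_{xy}$. The rounding theorem with $u_{xy}=e_x+e_y$ gives a symmetric outcome $Q$ with
$$\Big\|\sum_{x<y}(Q_{xy}-P_{xy})u_{xy}u_{xy}^T\Big\|\le12\gamma^{3/2}.$$
The diagonal of this matrix lists the changes in the row sums, and its off-diagonal part is $Q-P$. Thus $Q$ is γ-flat, its support lies in that of $P$, and each row has at most $2\gamma^{-3}$ non-zero entries.

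Put $Q'=Q-J/n$, so that $Q^k=Q'^k+\sum_{i<k}Q^i(J/n)Q'^{k-1-i}$. The absolute row sums of $Q$ and $Q'$ are at most 2 and 3. Hence, for $U\subseteq V$,
$$1_U^TQ^k1_U\le|U|\big(\gamma^k+3^k|U|/n\big).\tag{1}$$

**Step 2: sampling.** Form a digraph Γ by including each arc $(x,y)$ independently with probability $bQ_{xy}$. We also write Γ for its underlying graph. The bad events are:

- a given vertex has in-degree or out-degree outside $(1\pm\alpha)b$;
- a given cycle of length $2\le k\le g$ is present, where a 2-cycle means two opposite arcs.

Give each bad event the weight $2^k\Pr(B)$, with $k=1$ for degree events. By (1) and Chernoff's bound, the bad events involving an arc at a given vertex have total weight at most
$$\sum_{k=2}^g(4b)^k(\gamma^k+3^k/n)+8(1+2\gamma^{-3})e^{-\alpha^2b/20}\le\tfrac12 .$$
So the local lemma applies. **We condition on there being no bad event.** This multiplies the probability of an event determined by the arcs at $u$ vertices by at most $2^u$.

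**Step 3: a first moment bound.** Fix $v<n$ and define $\kappa=\kappa(v)>0$ by $\gamma^\kappa=v/n$. Note that $g\ge12\kappa$. Consider graphs $H\in\bigcup_m\mathcal H(v,m)$ with edges coloured red and blue, and with no red cycle of length at most $g$.

A red edge $xy$ has weight $Q_{xy}$ and a blue edge has weight $1/n$. Let $\operatorname{wt}(H)$ be the product of the edge weights. A red chain of length $k$ has *value* $\min(k,\kappa)$, and a chain containing a blue edge has value κ. Let $\Sigma=\Sigma(H)$ be the total value. We claim that
$$\sum_H\operatorname{wt}(H)\gamma^{-\Sigma(H)/4}\le C^v.\tag{2}$$

View the chains as the edges of a multigraph on the branch vertices, with $c$ components. Take a spanning forest of minimum value, and call the other chains *ears*.

For $0<s<\kappa$, let $m_s$ be the number of chains of value greater than $s$, and let $c_s$ be the number of components left after deleting them. Exactly $m_s-c_s+c$ ears have value greater than $s$. Each remaining component that is a tree meets at least three ends of deleted chains. Each other component contains a red cycle of total value greater than $g$. Hence $c_s\le2m_s/3+\Sigma/g$. Integrating over $s$ shows that the ears have total value at least
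$$\Sigma/3-\kappa\Sigma/g+\kappa c\ \ge\ \Sigma/4+\kappa c.$$
In (2) we may therefore replace $\gamma^{-\Sigma/4}$ by $(v/n)^c\prod_{\text{ears}}\gamma^{-\text{value}}$.

Removing the ears from $H$ leaves a coloured forest with $c$ components and $u\le v$ vertices. By choosing its roots, its plane shape, and then its edges, we see that these forests have total weight at most $\binom nc4^u3^u$. Also $\binom nc(v/n)^c\le e^v$.

Now fix the forest. By (1), the sum of $\operatorname{wt}\cdot\gamma^{-\text{value}}$ over possible red ears of length $k$ is at most $v(1+3^k)$. For ears containing a blue edge it is at most $(k3^{k-1}v^2/n)(n/v)$. The total is at most $5^kv$. So the sum over sets of ears of total length at most $v$ is at most $10^v\exp(\sum_{k\ge1}2^{-k}v)$. This proves (2).

By (2), Step 2 and Markov's inequality, with probability at least $0.9$ we have, for all $v<n$,
$$\sum_{H:\ \text{red edges in }\Gamma}b^{-\#\text{red}}\,n^{-\#\text{blue}}\,\gamma^{-\Sigma(H)/4}\le C^v.\tag{3}$$
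For $k>g$, the expected number of k-cycles in Γ is at most $(4b)^k(n\gamma^k+3^k)$, and $n\gamma^k\le1$. So with high probability Γ has at most $(Cb)^k$ k-cycles for every $k$.

Write $e(S,S')$ for the number of arcs from $S$ to $S'$, and put $s=\max(|S|,|S'|)$. With high probability,
$$\big|e(S,S')-b|S||S'|/n\big|\le\alpha bs\tag{4}$$
whenever $s\ge\gamma^3n$. Indeed, for each such $s$ the failure probability is at most $(en/s)^{2s}2^{s+1}e^{-\alpha^2bs/20}\le e^{-s}$. Fix Γ with all these properties.

**Step 4: local sparsity.** We claim that every subgraph $F\subseteq\Gamma$ with $e(F)\le v<n$ satisfies
$$e(F)-|V(F)|\le e(F)/\kappa(v).\tag{5}$$
A minimal counterexample has no vertex of degree below 2, no cycle component, and no chain of length at least $\kappa(v)$. Since $\kappa(e(F))\ge\kappa(v)$, colouring it red gives $\Sigma(F)=e(F)$. Its term in (3) is then $b^{24e(F)}$, which is impossible for large $b$.

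If $s<\gamma^3n$, then (5) shows that $S\cup S'$ spans at most $4s$ edges. Thus (4) holds for all $S,S'$.

Next, every $H\in\mathcal H(v,m)$ counted in (3) satisfies
$$\Sigma(H)\ge m\kappa/40.\tag{6}$$
To see this, apply (5) to the union of the $m'$ chains of value below $\kappa/10$. It gives $m'-2m/3\le m'/10$, so $m'\le3m/4$.

**Step 5: cleaning.** Put $r=\lfloor(1-4\alpha)b\rfloor$. By max-flow min-cut, Γ has a spanning subdigraph with all in-degrees and out-degrees equal to $r$, provided that $e(S,S')\ge r(|S|+|S'|-n)$ for all $S,S'$.

By symmetry assume $|S|\le|S'|$. Put $Y=V\setminus S'$; we may assume $|Y|<|S|$. The degree bounds and (4) give
$$e(S,S')/b\ge(|S|-|Y|)+|Y|(1-|S|/n)-2\alpha|S|.$$
If $|Y|\le|S|/2$, then $2\alpha|S|\le4\alpha(|S|-|Y|)$. Otherwise $|S|\le2n/3$, and the middle term is at least $|S|/6$. In both cases the condition holds.

The underlying graph $G$ of this subdigraph is D-regular, with $D=2r\ge b$. By (4), its discrepancy on $(S,S')$ is at most $24\alpha D\max(|S|,|S'|)$. It is also at most $D\min(|S|,|S'|)$. Taking the geometric mean and applying the converse mixing lemma gives (G1).

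We have $|M_{xy}|\le1/b$ on edges of $G$ and $|M_{xy}|\le2/n$ elsewhere. So (3) and (6) give (G3).

For (G2), the k-cycles through $x$ that use a non-edge of $G$ contribute at most $k2^k/n$. The k-cycles of $G$ contribute at most $C^k$ in total. By the girth condition, a k-cycle of $G$ through $x$ is determined by its first $k-\lfloor g/2\rfloor$ steps. These cycles therefore contribute at most $D^{-\lfloor g/2\rfloor}\le n^{-1/9}$. ∎

## 3. Signed sums over bijections

**Lemma 5.** *Let S be a rooted forest with N vertices, r roots and maximum degree at most Δ, and let $|X|=N$. Each edge e has a colour c(e). Each colour c has a complex $X\times X$ matrix $B_c$ and a number $p_c>0$, with $\sum_cp_c\le1$. Each root has a set of allowed images in X. Then*
$$\Big|\sum_\psi\prod_{uw}B_{c(uw)}(\psi u,\psi w)\Big|\le N^r(4e\Delta)^N\prod_{uw}\frac{\|B_{c(uw)}\|}{p_{c(uw)}}.$$
*Here ψ ranges over allowed bijections $V(S)\to X$, and uw over edges with parent u.*

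*Proof.* Split each colour into Δ copies so that edges with the same parent have distinct colours, and rescale the matrices. It then suffices to prove the bound $N^r(4e)^N$ when $\sum_c\|B_c\|\le1$.

The *shape* of a non-root vertex $w$ is the isomorphism type of the coloured subtree rooted at $w$, together with the colour of the edge above $w$. Its *rank* is $\lfloor\log_2L\rfloor$, where $L$ counts the childless vertices of that subtree. If $w$ has children, its *heavy child* is the one with largest $L$, with ties broken by a fixed order on colours.

The non-root vertices split into maximal paths that follow heavy children. Give each path the rank of its top vertex. A path hanging from another has smaller rank. Hence the number $r_j$ of paths of rank $j$ is at most $2^{-j}N$. Let $N_j$ be their total number of vertices.

A *state* assigns to each $x\in X$ either "blank" or a possibly empty set of shapes. We treat states, and the extended states below, as orthonormal basis vectors.

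Let $S_j$ be the subforest on the roots and the paths of rank at least $j$. An allowed injection $\psi:V(S_j)\to X$ defines a state $\omega_\psi$: the site $\psi(u)$ receives the shapes of the children of $u$ outside $S_j$, and all other sites are blank. Put
$$\Psi_j=\sum_\psi\Big(\prod_{uw\in S_j}B_{c(uw)}(\psi u,\psi w)\Big)\omega_\psi .$$
For large $j$ we have $\|\Psi_j\|\le N^r$, and $\|\Psi_0\|$ is the quantity to be bounded. The following linear operations turn $\Psi_{j+1}$ into $\Psi_j$.

1. *Load.* Each state occurring in $\Psi_{j+1}$ contains exactly $r_j$ pairs (site, shape of rank $j$). Remove these shapes, put the pairs in a queue, and average over the $r_j!$ orders. Also start an empty list. Distinct states have orthogonal images, so this operation has norm $(r_j!)^{-1/2}$.

2. *Step*, repeated $N_j$ times. Let $(x,\beta)$ be the front pair, and let $c$ be the top colour of β. Replace $x$ by each $y\in X$, with coefficient $B_c(x,y)$. Discard the term unless $y$ is blank. Write at $y$ the set of shapes of the non-heavy children in β. If there is a heavy child, of shape $\beta'$, make $(y,\beta')$ the front pair. Otherwise delete the front pair and append $y$ to the list.

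   For fixed $c$ and a fixed one of these two cases, this is an operator of norm at most $\|B_c\|$ followed by a partial injection of basis vectors. Indeed, $y$ and β can be read from the outcome. So one step has norm at most 2.

3. *Erase* the list, which now has length $r_j$. This has norm at most $N^{r_j/2}$.

Finally, $N^{r_j}/r_j!\le2^{jr_j}\exp(2^{-j}N)$ and $\sum_jjr_j\le2N$. So the product of all the norms is at most $2^N(4^Ne^{2N})^{1/2}=(4e)^N$. ∎

## 4. A zero-free partition function

Let $\xi_x=2e^{i\vartheta_x}$, $x\in V$, be independent, where $\vartheta_x$ has density $(1+\cos\vartheta)/2\pi$. Then $\mathbb E\xi_x=1$ and $\mathbb E\xi_x^k=0$ for $k\ge2$. So the expectation of a polynomial in ξ is the sum of the coefficients of its multi-affine monomials. Write $p\equiv p'$ if $p$ and $p'$ have the same multi-affine part. This relation respects sums and products.

For a forest $S$ put
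$$h_S(\xi)=\sum_{\psi:V(S)\to V}\ \prod_{uw\in S}M_{\psi u,\psi w}\prod_u\xi_{\psi u}.$$
Thus $\mathbb Eh_S$ is the sum of $\prod M_{\psi u,\psi w}$ over injective ψ.

**Theorem 6.** *For all Δ and R ≥ 1 there is ε > 0 such that the following holds for G as in Proposition 4 and n large. Let $K_1,\dots,K_r$ be trees with at least one edge and maximum degree at most Δ. Let $a_i\in\mathbb C$ satisfy $\sum|a_i|\le1$, and put*
$$\Xi(z)=\mathbb E\exp\Big(\sum_ia_iz^{e(K_i)}h_{K_i}\Big).$$
*Then $0<|\Xi(z)|\le(8e^2\Delta)^n$ for all complex $|z|\le R$.*

Choose ρ small in terms of $R$ and Δ, then $R'$ large, and then ε small.

By Lemma 5, applied to each possible image set, a forest $S$ with $j$ components and maximum degree at most Δ has $|\mathbb Eh_S|\le2^nn^j(4e\Delta)^n\varepsilon^{e(S)}$. Expanding the exponential gives
$$|\Xi(z)|\le(8e^2\Delta)^n\qquad(|z|\le1/\varepsilon).\tag{7}$$
It remains to prove that Ξ does not vanish. Throughout, $|z|\le R'$, and all estimates are uniform in the trees and in the $a_i$.

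### 4.1 The loop series

A *decoration* of a graph assigns to each edge a *letter* from a fixed alphabet. A letter is read in a direction along the edge, and the opposite direction gives its reverse letter. Each letter is either *through* or *cut*, as is its reverse.

A *cluster* is a component of the spanning subgraph of through edges. Its *type* is its isomorphism class, including all edge-ends at its vertices and their letters, but ignoring where the cut edges lead. Let $h(Z)$ be the number of edge-ends at the vertices of a cluster $Z$.

**Lemma 7.** *We have $\Xi=\Xi_0\sum_Hw(H)$, summed over subgraphs $H\subseteq K_n$ of minimum degree at least 2, with $w(\emptyset)=1$. These functions are holomorphic in z, and $|\Xi_0|\ge C^{-n}$. Moreover, for an alphabet of 40 letters,*
$$w(H)=z^{e(H)}\sum_{\text{decorations }\ell}\ \prod_{\text{clusters }Z}\zeta(Z)\prod_{xy\in H}M_{\ell(xy)}(x,y),\tag{8}$$
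*where, for each z:*

- *$M_\ell$ is symmetric and unchanged by reversing ℓ, with $\|M_\ell\|\le8\varepsilon$ and $|M_\ell(x,y)|\le8|M_{xy}|$;*
- *$\zeta(Z)$ depends only on the type of Z, satisfies $|\zeta(Z)|\le C^{h(Z)}$, and vanishes unless Z is a tree of maximum degree at most Δ.*

*Proof.* **A local description.** Let $K$ be the disjoint union of the trees. Put $a_u=a_i$ for one chosen vertex $u$ of each $K_i$, and $a_u=1$ for all other vertices.

A *local state* at $x\in V$ is either empty, with weight 1, or a vertex $u\in K$ with an injection $\iota:N(u)\to V\setminus\{x\}$, with weight $a_u$. Towards $y$ it shows the arc $\sigma=(u,w)$ if $\iota(w)=y$, and the symbol 0 if there is no such $w$. Write $\bar\sigma$ for the reverse arc.

Give a pair $xy$ showing symbols $\sigma,\sigma'$ the weight $\beta(\sigma,\sigma')$. This is 1 if both symbols are 0, is $zM_{xy}$ if they are reverse arcs, and is 0 otherwise. A connected cover of a tree is a copy of that tree, so consistent assignments of local states are exactly the sets of disjoint embedded copies of the $K_i$. Hence Ξ is the sum, over all assignments, of the product of the vertex and pair weights.

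**An algebra.** Put $\tau=D^{-1/2}\le\varepsilon$ and $\theta=2R'\tau$. We may assume $8\Delta\theta<1/100$. Let $\mathcal B_k$ be the algebra of polynomials in $\chi_1,\dots,\chi_k$ with $\chi_i^2=\chi_i$. Give it the submultiplicative norm
$$\Big\|\sum_Ic_I\prod_{i\in I}\chi_i\Big\|=\sum_I|c_I|\tau^{-|I|}.$$
To evaluate a variable χ at a pair $xy$, set $\chi=A_G(x,y)$.

The element $t=z(\chi/D-1/(n-1))\in\mathcal B_1$ evaluates to $zM_{xy}$, and $\|t\|\le\theta$. For $f\in\mathcal B_1$, the sum $\mathsf s(f)=\sum_{y\ne x}f(xy)$ is independent of $x$, because $G$ is regular. If $f=c_0+c_1\chi$, then $\mathsf s(tf)=c_1z(1-D/(n-1))$. Hence $|\mathsf s(tf)|\le\theta\|f\|$.

Suppose each arc $(u,w)$ has a *message* $f_{uw}\in\mathcal B_1$. For $Y\subseteq N(u)$ define
$$\Pi^k_{u,Y}=\sum_{\pi}\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)!\Big(\mathsf s(g_B)-\sum_{i=1}^kg_B(\chi_i)\Big),\qquad g_B=\prod_{w\in B}tf_{uw},$$
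where π ranges over partitions of $Y$. Evaluate this at distinct pairs $xy_1,\dots,xy_k$. By Möbius inversion, the result is the sum of $\prod_{w\in Y}(tf_{uw})(x\iota(w))$ over injections $\iota:Y\to V\setminus\{x,y_1,\dots,y_k\}$. Also,
$$\|\Pi^k_{u,Y}\|\le\prod_{w\in Y}\big(\Delta(1+k)\theta\|f_{uw}\|\big).\tag{9}$$

**Choosing the messages.** We solve, in $\mathcal B_1$,
$$f_{uw}=\nu^{-1}a_w\Pi^1_{w,N(w)\setminus\{u\}},\qquad \nu=1+\sum_ua_u\Pi^1_{u,N(u)}.\tag{10}$$
Let $K_{uw}$ be the component of $K-uw$ containing $w$. Given ν with $\|\nu-1\|\le1/2$, the first equation defines the messages recursively. By (9) and induction,
$$\|f_{uw}\|\le2(4\Delta\theta)^{e(K_{uw})}\prod_{u'\in K_{uw}}|a_{u'}|.\tag{11}$$
The right side of the second equation is then holomorphic in ν. Its distance from 1 is at most
$$\sum_i|a_i|(e(K_i)+1)(4\Delta\theta)^{e(K_i)}\le1/100.$$
By Cauchy's estimate, this map is a contraction of the ball $\|\nu-1\|\le1/4$. Its fixed point solves (10), and is holomorphic in $z$ as a uniform limit of iterates.

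Put
$$\nu_0=1+\sum_ua_u\Pi^0_{u,N(u)},\qquad q=\sum_{\text{arcs }\sigma}f_\sigma f_{\bar\sigma}.$$
The same estimates give $|\nu_0-1|\le1/100$ and $\|q\|\le8$.

**Expanding.** Put $\varphi(0)=1$ and $\varphi(\sigma)=tf_\sigma$. On each pair we have $(1+tq)\beta=\varphi\otimes\varphi+\beta'$, where, for arcs $\sigma,\sigma'$,
$$\begin{aligned}\beta'(0,0)&=tq,\qquad\beta'(\sigma,0)=\beta'(0,\sigma)=-tf_\sigma,\\ \beta'(\sigma,\sigma')&=t(1+tq)\mathbf 1_{\sigma'=\bar\sigma}-t^2f_\sigma f_{\sigma'}.\end{aligned}\tag{12}$$
Expand the product over pairs, and let $H$ consist of the pairs on which $\beta'$ is chosen. A vertex outside $H$ contributes $\nu_0$.

Suppose $x$ has degree 1 in $H$. By (10), its states showing 0 on that edge have total weight ν, including their φ factors. Those showing σ have total weight $\nu f_{\bar\sigma}$. From (12),
$$\beta'(0,\cdot)+\sum_\sigma f_{\bar\sigma}\beta'(\sigma,\cdot)=0.$$
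So graphs with a vertex of degree 1 contribute nothing. This gives the expansion, with
$$\Xi_0=\nu_0^n\prod_{x<y}\big(1+(tq)(xy)\big)^{-1}.$$
We have $|\sum_{x<y}(tq)(xy)|\le4\theta n$. Since $\sum_yM_{xy}^2\le1/D$, we also have $\sum_{x<y}|(tq)(xy)|^2\le8\theta^2n$. The inequality $|1+s|\le\exp(\operatorname{Re}s+|s|^2/2)$ now gives $|\Xi_0|\ge C^{-n}$.

**The form of $w(H)$.** Choose one of the five terms of (12) on each edge of $H$. The term with the indicator is *through*, and the other four are *cut*. Call an end of a cut edge *marked* if it shows an arc σ, and assign the factor $f_\sigma$ to that end. The factor left on the edge is $t$ times one of $1+tq$, $q$, $-1$, $-t$. Each of these four has norm at most 8.

The sum over local states now factorises over clusters. Consider a cluster $Z$ with $h=h(Z)$. Give each of its edge-ends its own variable χ. Its factor, including $\nu_0^{-|Z|}$, is then an element of $\mathcal B_h$ determined by the abstract cluster and its marks.

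The empty state is possible only for a single vertex with no marked end, and then contributes $\nu_0^{-1}$. For the other states, regard the marked ends as pendant edges. The states define a locally injective homomorphism of the resulting graph into some $K_i$. So this graph is a tree, embedded in $K_i$, with $h'\le h$ edges.

There are at most $2^{e(K_i)}\Delta^h$ such embeddings. By (9) and (11), each contributes an element of norm at most
$$4^h|a_i|(4\Delta\theta)^{e(K_i)-h'}\prod_{x\in Z}(1+\deg_Hx)^\Delta .$$
Summing over embeddings and over $i$ shows that the cluster factor has norm at most $C^h$.

Finally, expand all cluster factors and edge factors in monomials in the variables $\tau\chi$. The coefficients are bounded by the norms. A letter records the choice among the five terms, and whether $\tau\chi$ is taken at each end and in the edge factor. This gives $5\cdot2^3$ letters, with
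$$M_\ell(x,y)=c_\ell M_{xy}\,(\tau A_G(x,y))^{j},\qquad|c_\ell|\le8,\quad0\le j\le3.$$
The bound $\|M_\ell\|\le8\varepsilon$ follows from (G1) if $j=0$, and from $\tau\le\varepsilon$ otherwise. ∎

In particular, $w$ is multiplicative over components, and
$$|w(H)|\le(C|z|)^{e(H)}|M|^H.\tag{13}$$

### 4.2 Graphs with few chains

Write $\xi^H=\prod_{x\in V(H)}\xi_x$, and let $\|p\|_\infty$ be the maximum of $|p(\xi)|$ over all ξ with every $|\xi_x|=2$.

**Lemma 8.** *For $v<n$ there is a polynomial $U\equiv\sum_{H\in\mathcal H(v,m)}w(H)\xi^H$ with*
$$\|U\|_\infty\le(C|z|)^v(n/v)^m\varepsilon^{v-m}.$$

*Proof.* Use (8). Call a chain *solid* if all its edges are through, and *broken* otherwise. Orient each broken chain in both possible ways, each with weight 1/2. An oriented chain carries a *word* of letters.

Let $X$ be the set of branch vertices. In a non-zero term, the solid chains form a forest $S$ on $X$ of maximum degree at most Δ. The *profile* of $x\in X$ consists of two multisets: the words of the broken chains leaving $x$, and the words of those entering $x$.

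Let $[S]$ be the isomorphism type of $S$, with words on its edges and profiles on its vertices. It determines the types of all clusters, including those inside broken chains. Hence it determines $\prod\zeta(Z)$, which has modulus at most $C^v$. It also determines $v$, $m$, the number of broken chains, and the degrees of the branch vertices.

Fix the following data:

1. the set $X$;
2. the profile of each $x\in X$;
3. the simple graph $H_1$ of broken chains of length 1, with their orientations and letters;
4. the type $[S]$.

Put $\Lambda=\operatorname{diag}(\xi)$. For a word $c=\ell_1\cdots\ell_k$, let $N_c$ be the $X\times X$ submatrix of $M_{\ell_1}\Lambda M_{\ell_2}\cdots\Lambda M_{\ell_k}$, with two changes. If $k=1$, set the entries on $H_1$ to zero. If $k=2$, set the diagonal to zero. These changes exclude the only ways in which chains with distinct interior vertices could repeat an edge. Using absolute row sums for $k=1$ and operator norms for $k\ge2$, we get
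$$\|N_c\|\le C^k\varepsilon^{k-1}.\tag{14}$$

Up to ≡ and the scalar factors already described, the sum over all remaining choices is
$$\prod_{x\in X}\xi_x\cdot\prod_{xy\in H_1}M_{\ell(xy)}(x,y)\cdot\Phi_1\Phi_2,$$
with $\Phi_1$ and $\Phi_2$ defined below. Terms in which an interior vertex is repeated or lies in $X$ are not multi-affine, so they do no harm.

*Broken chains of length at least 2.* Suppose the word $c$ is used $k_c$ times, leaving $x$ exactly $\alpha_x$ times and entering it $\alpha'_x$ times. Its contribution is the coefficient of $\prod_xs_x^{\alpha_x}(s'_x)^{\alpha'_x}$ in $\exp(s^TN_cs')$. Let $\Phi_1$ be the product of these contributions.

To bound one of them, set the absent variables to zero. At most $k_c$ variables of each kind remain. Cauchy's estimate with radius $\|N_c\|^{-1/2}$ bounds the coefficient by $(e\|N_c\|)^{k_c}$.

*Solid chains.* Put
$$\Phi_2=\frac1{|\operatorname{Aut}S|}\sum_\psi\prod_{uw\in S}N_{c(uw)}(\psi u,\psi w).$$
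Here ψ ranges over profile-preserving bijections from a fixed representative of $[S]$ to $X$, and automorphisms preserve words and profiles.

Root the $j$ components of $S$. Colour an edge $uw$ by its word together with the profile of the child $w$. In its matrix, set to zero the columns of vertices with any other profile. There are at most $C^k$ colours containing $k$ letters, and the colours on $S$ contain at most $2v$ letters in total. Lemma 5 with $p_c=(2C)^{-k}$, together with $|X|^j\le e^vj!$, gives
$$|\Phi_2|\le C^v\frac{j!}{|\operatorname{Aut}S|}\prod_{uw\in S}\|N_{c(uw)}\|.$$

By (14), the norms of all the chain matrices multiply to at most $C^v\varepsilon^{v-m}$. It remains to sum over the four kinds of data.

1. There are at most $\sum_{i\le m}\binom ni\le e^v(n/v)^m$ sets $X$.
2. There are at most $C^v$ assignments of profiles, since each is described by a string of length $O(v)$ over a fixed alphabet.
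3. The factors on $H_1$ have absolute sum at most $C^v\prod_{\{x,y\}\subseteq X}(1+|M_{xy}|)\le C^ve^{|X|}$.
4. The sum of $j!/|\operatorname{Aut}S|$ over types is at most the number of ordered lists of component types. Encoding such a list as a plane forest with letters bounds this by $C^v$.

Multiplying these bounds proves the lemma. ∎

### 4.3 Proof of Theorem 6

**Components other than cycles.** Let $v\le\rho n$, and consider $\sum_{H\in\mathcal H(v,m)}w(H)\xi^H$.

If $(v/n)^m\le\rho^{v/2}$, then (13) and (G3) bound this sum by $(C|z|\rho^{1/320})^v$. Otherwise $m<v/2$, and Lemma 8 gives an equivalent polynomial bounded by $(C|z|)^v(\varepsilon/\rho)^{v/2}$.

Sum over $m\le v$. By the choice of ρ and ε, we obtain polynomials $U_v$ with
$$U_v\equiv\sum_m\sum_{H\in\mathcal H(v,m)}w(H)\xi^H,\qquad\|U_v\|_\infty\le\Big(\frac{|z|}{4R}\Big)^v.\tag{15}$$

**Cycles.** Put $k_0=4\log n/\log(1/\varepsilon)$. For $3\le k\le k_0$, let $W_k=\sum_Ow(O)\xi^O$, summed over k-cycles. For $k_0<k\le n$, use instead the equivalent polynomial
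$$W_k=\frac{z^k}{2k}\sum_{\ell_1,\dots,\ell_k}\Big(\prod_Z\zeta(Z)\Big)\operatorname{tr}(M_{\ell_1}\Lambda\cdots M_{\ell_k}\Lambda).$$
It satisfies $\|W_k\|_\infty\le n(CR'\varepsilon)^k\le n\varepsilon^{k/2}$. So the long cycles contribute at most $2/n$ to $W=\sum_kW_k$.

Let $c_x$ be the sum of $2^{e(O)}|w(O)|$ over cycles $O$ through $x$ of length at most $k_0$. By (13) and (G2), for ε small enough,
$$\sum_xc_x\le\sum_{k\le k_0}(CR')^k\le n^{1/20},\qquad\max_xc_x\le n^{1/20-1/9}.$$
Thus $\|W\|_\infty\le n^{1/20}+1$ and $\sum_xc_x^2\le n^{-1/90}$. McDiarmid's inequality, applied to the real and imaginary parts of the short-cycle sum, gives
$$\mathbb E\big|e^{W-\mathbb EW}-1\big|=o(1).\tag{16}$$

Let $L(z)=\sum_Hw(H)$ be the whole series. Let $L'(z)$ be its restriction to graphs whose non-cycle components have at most $\rho n$ edges in total. Taking the expectation enforces vertex-disjointness, so
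$$L'(z)=\mathbb E\Big[e^W\Big(1+\sum_{1\le v\le\rho n}U_v\Big)\Big].$$
For $|z|\le R$, (15) gives $\sum_v\|U_v\|_\infty\le1/3$. Together with (16), this yields
$$|L'(z)|\ge\big(\tfrac23-o(1)\big)\,|e^{\mathbb EW}|\ge e^{-\sqrt n}\qquad(|z|\le R).\tag{17}$$

**The tail.** By (13), $L-L'$ vanishes to order at least $\rho n$ at $z=0$. On the circle $|z|=R'$ we have $|L|\le C^n$, by (7) and Lemma 7. On the same circle, (15) gives $|L'|\le ne^{\sqrt n}(R'/4R)^{\rho n}$.

We may assume $R'\ge4RC^{1/\rho}$. Schwarz's lemma then gives, for $|z|\le R$,
$$|L(z)-L'(z)|\le4^{-\rho n}\big(1+ne^{\sqrt n}\big)<e^{-\sqrt n}.$$
By (17), $L(z)\ne0$. Hence $\Xi(z)\ne0$. ∎

## 5. Proof of Theorem 2

Take $R$ large in terms of Δ, take ε from Theorem 6, and take $G$ from Proposition 4. Let $T$ be an n-vertex tree of maximum degree at most Δ. For a uniformly random bijection $\phi:V(T)\to V$, put
$$\mathcal Z=\mathbb E_\phi\prod_{uw\in T}\big(1+(n-1)M_{\phi u,\phi w}\big).$$
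The product vanishes unless φ embeds $T$ in $G$. So it suffices to show that $\mathcal Z>0$.

Regard an edge set $S\subseteq E(T)$ as a forest with $v(S)$ vertices, none of them isolated. Expanding the product and using $k!=\int_0^\infty s^ke^{-s}\,ds$ gives
$$\mathcal Z=\sum_S\frac{(n-v(S))!}{n!}(n-1)^{|S|}\,\mathbb Eh_S=\frac1{n!}\int_0^\infty s^ne^{-s}F(n/s)\,ds,\tag{18}$$
where
$$F(y)=\sum_S(y/n)^{v(S)}(n-1)^{|S|}\,\mathbb Eh_S .$$
This is a real polynomial of degree at most $n$.

**Cumulants.** Let $B\subseteq E(T)$ be non-empty, with components $K_1,\dots,K_r$. Let $\operatorname{cum}(B)$ be the joint cumulant of $h_{K_1},\dots,h_{K_r}$.

By Theorem 6, $\log\Xi(R)$ is holomorphic in $(a_1,\dots,a_r)$ on the polydisc $|a_i|\le1/r$. It vanishes at the origin, and its real part is at most $Cn$. Its coefficient of $a_1\cdots a_r$ is $R^{|B|}\operatorname{cum}(B)$.

Up to the factor $-2r^r$, this coefficient is a Fourier coefficient of $Cn-\operatorname{Re}\log\Xi(R)$ on the torus $|a_i|=1/r$. That function is non-negative and has mean $Cn$. Hence
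$$|\operatorname{cum}(B)|\le Cn\,r^rR^{-|B|},\tag{19}$$
with $C$ independent of $R$.

Put $\omega(B)=(y/n)^{v(B)}(n-1)^{|B|}\operatorname{cum}(B)$. By the moment–cumulant formula, $F(y)$ is the sum of $\prod\omega(B)$ over all families of pairwise vertex-disjoint non-empty edge sets $B$.

At most $\Delta^{2k}$ subtrees of $T$ with $k$ edges contain a given vertex. Put $\delta=\sum_{k\ge1}(1600\Delta^2/R)^k$. We have $v(B)=|B|+r\le2|B|$. So for $|y|\le20$ and any $u\in V(T)$, (19) gives
$$\sum_{B:\,u\in V(B)}2^{v(B)}|\omega(B)|\le\sum_{r\ge1}Cn^{1-r}r^r\,\delta\,\frac{(n\delta)^{r-1}}{(r-1)!}\le C\sum_{r\ge1}r(e\delta)^r\le\frac1{10},\tag{20}$$
provided $R$ is large.

**Positivity.** We use the standard induction of Dobrushin [6]. Let $F_U$ be the sum restricted to families contained in $U\subseteq V(T)$. For $u\in U$,
$$F_U=F_{U-u}+\sum_{B:\ u\in V(B)\subseteq U}\omega(B)F_{U\setminus V(B)}.$$
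By (20) and induction on $|U|$, we have $F_U\ne0$ and $|F_U/F_{U-u}-1|\le1/10$. Consequently:

- $F(y)\ge0.9^n$ for real $0\le y\le20$;
- $|F(y)|\le1.1^n$ for complex $|y|\le20$;
- $|F(y)|\le1.1^n(y/20)^n$ for $y\ge20$, by the maximum principle and $\deg F\le n$.

Split the integral in (18) at $s=n/20$. Since $n!\ge(n/e)^n$, the range $s\le n/20$ contributes at most $(1.1e/20)^n\le0.15^n$ in modulus. The other range carries at least half of the probability measure $s^ne^{-s}ds/n!$. Therefore
$$\mathcal Z\ge\tfrac12\,0.9^n-0.15^n>0.\qquad∎$$

## 6. Proof of Corollary 3

Part (a) follows from Theorem 1 and Friedman's theorem [9] that $\lambda\le2\sqrt{d-1}+o(1)$ with high probability.

For (b), put $d=pn=(1+\delta)\log n$ and let $A$ be the adjacency matrix. With high probability, all degrees are $\Omega_\delta(d)$, and $\|A-pJ\|=O(\sqrt d)$ by [15, Theorem 5.2].

Fix a small β > 0, and let $B$ be the set of vertices with degree outside $(1\pm\beta)d$. By Chernoff's bound, a vertex lies in $B$ with probability $n^{-\Omega(1)}$. For fixed $k$, the expected number of vertices with at least $k$ neighbours in $B$ is at most $nd^kn^{-\Omega(k)}$. So with high probability $|B|=o(n)$ and every vertex has $O(1)$ neighbours in $B$.

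Put $\Theta=\operatorname{diag}(d/\deg x)$ and $P=\Theta A\Theta/d$. The row sums of $P$ are $1+O(\beta)+o(1)$. Also,
$$\|P-\Theta J\Theta/n\|=o(1),\qquad\|\Theta\mathbf 1-\mathbf 1\|_2\le(2\beta+o(1))\sqrt n.$$
Thus $P$ is $O(\beta)$-flat, and Theorem 2 applies. ∎

**Remark.** We have not optimised the dependence on Δ. The proof uses the spectral hypothesis throughout, and does not settle the analogous question for the purely combinatorial expanders of [7].
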